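# Endpoint bilinear restriction: the optimal Lorentz space and the critical mixed norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $L^2\times L^2$ bilinear extension estimate in $\mathbb R^{1+n}$, $n\ge2$, at the endpoint $p=\frac{n+3}{n+1}$, for all pairs of hypersurfaces satisfying the standard transversality and curvature condition. The estimate holds in the Lorentz space $L^{p,1}$, and no rearrangement-invariant norm gives a stronger result. We also decide the critical mixed-norm estimate in every dimension. It is true for $n=2$ and $n\ge4$, and false for $n=3$.

## 1. Introduction

Throughout,
$$n\ge2,\qquad p=\frac{n+3}{n+1},\qquad \sigma=\frac{n-1}2 .$$
For $j=1,2$, let $K_j\subset\mathbb R^n$ be compact and let $\Phi_j$ be real and smooth near $K_j$. Put
$$E_jf(t,x)=\int_{K_j}e^{i(x\cdot\xi+t\Phi_j(\xi))}f(\xi)\,d\xi .$$
We use the usual hypothesis of the bilinear theory (see [SL, Be, Ca]).

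**(H)** For all $\xi_1\in K_1$ and $\xi_2\in K_2$, the vector $w=\nabla\Phi_1(\xi_1)-\nabla\Phi_2(\xi_2)$ is nonzero, and both quadratic forms $D^2\Phi_j(\xi_j)$ are nondegenerate on $w^\perp$.

Geometrically, the two tangent planes are distinct, and both second fundamental forms are nondegenerate on their intersection. This holds for any two disjoint compact subsets of the paraboloid. It also holds for transverse pieces of the sphere, of any surfaces with definite second fundamental forms, and of the light cone.

We study the estimate
$$\|E_1f\,E_2g\|_{L^q_tL^r_x(\mathbb R^{1+n})}\le C\|f\|_2\|g\|_2,\qquad 1\le q,r\le\infty. \tag{1}$$
If the $K_j$ have nonempty interior, a well-known necessary condition is
$$\frac1q\le\frac{n+1}2\Big(1-\frac1r\Big). \tag{2}$$

### Previous results

For $q=r>p$, (1) was proved by Wolff [W] for the cone, and by Tao [T2] for the paraboloid and elliptic surfaces. S. Lee [SL], Vargas [V], Bejenaru [Be] and Candy [Ca] treated more general surfaces. Mixed norms were treated by Lee and Vargas [LV] and in [Ca]. All these results require strict inequality in (2).

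Equality has been reached for the two model surfaces. The endpoint $q=r=p$ is due to Tao [T1] for the cone, and to J. Lee [JL] and Yang [Y] for the paraboloid. Temur [Te] (cone) and Yang [Y] (paraboloid) obtained the line of equality in (2), for $r\le2$, except for the *critical index*
$$(q,r)=\Big(\frac43,2\Big)\quad(n=2),\qquad (q,r)=\Big(1,\frac{n+1}{n-1}\Big)\quad(n\ge3).$$
The estimate at the critical index is conjectured in [Y] and left open there.

### New results

Write $\|H\|_{L^{p,1}}=\int_0^\infty|\{|H|>\lambda\}|^{1/p}\,d\lambda$. Recall that $L^{p,1}\subsetneq L^p$.

**Theorem 1.** Under (H),
$$\|E_1f\,E_2g\|_{L^{p,1}(\mathbb R^{1+n})}\le C\|f\|_2\|g\|_2 .$$

The norm is rotation invariant. By a finite partition, the theorem therefore applies to any two compact hypersurface pieces satisfying the geometric form of (H), whether or not they are graphs.

For the paraboloid and the cone, Theorem 1 strengthens the endpoint theorems of [JL, Y, T1]. For general surfaces, including the sphere, it is to my knowledge new even with $L^p$ in place of $L^{p,1}$. Section 8 shows that it is optimal.

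**Theorem 2.**

(a) Assume (H), (2) and $r\le2$. Then (1) holds provided $(n,q,r)\ne(3,1,2)$. In particular it holds at the critical index for $n=2$ and for all $n\ge4$.

(b) If $n=3$ and the $K_j$ have nonempty interior, then (1) fails at $(q,r)=(1,2)$, whatever the phases.

(c) If $n=3$, (H) holds, and each $D^2\Phi_j$ is invertible on $K_j$, then (1) holds for $q=1$ and every $r>2$.

Thus the conjecture in [Y] is true exactly when $n\ne3$. For the cone, (b) already follows from Tao's $L^1_tL^\infty_x$ counterexample [T3] and Bernstein's inequality. For the paraboloid, (c) shows that the failure occurs at a single pair of exponents. Bernstein's inequality gives the following classification.

**Corollary.** For disjoint compact subsets of the paraboloid with nonempty interior, and $n\ge3$, estimate (1) holds if and only if (2) holds and $(n,q,r)\ne(3,1,2)$. For $n=2$ and $r\le2$, it holds if and only if (2) holds.

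We do not address the range $n=2$, $r>2$, $q<4/3$.

Theorem 1 and most of Theorem 2(a) follow from one weighted inequality.

**Theorem 3.** Assume (H) and let $2<s\le\frac{n+3}2$. Suppose that for every bounded interval $I$ and every $\lambda>0$,
$$|\{(t,x)\in I\times\mathbb R^n:\ |V(t,x)|>\lambda\}|\le\lambda^{-s}|I|^{\frac{n+3}2-s}. \tag{3}$$
Then $\int|V|\,|E_1f|\,|E_2g|\le C_s\|f\|_2\|g\|_2$.

### Method

We decompose the weight $V$ and study the operator $A_V=E_2^*VE_1$. The key estimate (Proposition 4) says that weights separated in time give almost orthogonal operators, with a sharp bound. The rest is repeated use of the Cotlar–Stein lemma. No earlier bilinear restriction theorem is used.

Several ingredients come from earlier work:

- The geometry in Proposition 4 is Wolff's bush argument [W], with Tao's observation [T2] that the relevant directions lie on a hypersurface.
- The crossed Cauchy–Schwarz step is a dual counterpart of the wave-table estimates of [T1, Be, Ca].
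- Averaging over the position of gaps is an idea from [T1].
- The dyadic decomposition in time is as in [KT].
- Random signs were used for a related counterexample in [T3].

## 2. Reductions and notation

In Sections 2–6 we assume (H). Implicit constants depend only on $n$, the surfaces and the exponents. We write $d=n+1$, $\langle x\rangle=(1+|x|^2)^{1/2}$, $\Sigma_j(\xi)=(\Phi_j(\xi),\xi)$ and $\widehat F(\zeta)=\int_{\mathbb R^d} e^{-iz\cdot\zeta}F(z)\,dz$.

For $\{j,k\}=\{1,2\}$, consider the $d\times d$ determinant
$$\Delta_j(\xi,\eta,\eta')=\det\begin{pmatrix}\nabla\Phi_j(\xi)-\nabla\Phi_k(\eta)&D^2\Phi_j(\xi)\\ 0&(\nabla\Phi_j(\xi)-\nabla\Phi_k(\eta'))^{T}\end{pmatrix}.$$
Hypothesis (H) says exactly that $\Delta_j(\xi,\eta,\eta)\ne0$ on $K_j\times K_k$. By compactness and a finite partition, we may assume that $K_j$ lies in a ball $B_j$, that $\Phi_j$ is smooth near the closure of the concentric ball $4B_j$, and that
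$$|\Delta_j(\xi,\eta,\eta')|\gtrsim1\qquad(\xi\in4B_j,\ \ \eta,\eta'\in4B_k). \tag{4}$$
Choose real $a_j\in C_c^\infty(2B_j)$ equal to $1$ on $B_j$. It suffices to prove the positive results for
$$E_jf(z)=\int e^{iz\cdot\Sigma_j(\xi)}a_j(\xi)f(\xi)\,d\xi,\qquad f\in L^2(\mathbb R^n).$$

A *weight* is a bounded, compactly supported, measurable complex function on $\mathbb R^{1+n}$. For a weight $V$, define $A_V=E_2^*VE_1$ on $L^2(\mathbb R^n)$ by
$$\langle A_Vf,g\rangle=\int V\,E_1f\,\overline{E_2g}.$$
For a measurable set of times $S$, put $V_S(t,x)=1_S(t)V(t,x)$ and $A_V(S)=A_{V_S}$. Since $\|E_jf(t)\|_2+\|E_jf(t)\|_\infty\lesssim\|f\|_2$, we have
$$\|A_V\|\lesssim\|V\|_{L^1_tL^s_x}\qquad(1\le s\le\infty). \tag{5}$$

For bounded operators put
$$\Theta(A,B)=\max(\|AB^*\|,\|A^*B\|).$$
This is symmetric, subadditive in each argument, and at most $\|A\|\|B\|$. The Cotlar–Stein lemma [St, Ch. VII] states that, for a finite family,
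$$\Big\|\sum_iA_i\Big\|\le\max_i\sum_k\Theta(A_i,A_k)^{1/2}. \tag{6}$$
It matters below that the constant in (6) is $1$.

Finally, $A_V^*=E_1^*\overline VE_2$, and our hypotheses are symmetric in the two phases. So in each estimate for $\Theta(A_V,A_W)$ it suffices to treat $A_VA_W^*$.

## 3. The separation estimate

**Proposition 4.** Let $V,W$ be weights and suppose $\operatorname{dist}(S,T)\ge R>0$. Then
$$\Theta\big(A_V(S),A_W(T)\big)\lesssim R^{-\sigma}\|V_S\|_2\|W_T\|_2 .$$

Let $R_0$ be a large constant that is a power of $2$. In the next two lemmas, $R\ge R_0$ and $\rho=R^{1/2}$. Put $\omega(x)=\langle x/\rho\rangle^{-d}$ on $\mathbb R^n$. Then
$$\int\omega\lesssim\rho^n,\qquad \omega*\omega\lesssim\rho^n\omega,\qquad \omega(x+h)\lesssim\langle h/\rho\rangle^d\,\omega(x). \tag{7}$$

Fix a Schwartz function $\chi$ on $\mathbb R^d$ with $\widehat\chi$ supported in the unit ball, and a smooth $\psi$ supported in the unit ball, such that $\int\psi\chi=1$. For $v=E_2g$ and $y\in\mathbb R^d$, put
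$$v_y(z)=\chi\Big(\frac{z-y}\rho\Big)v(z),\qquad m(y)=\rho^{-d}\|v_y\|_2^2 .$$
The first lemma dominates this local energy by a positive superposition of tubes.

**Lemma 5.** There is a positive measure $\mu$ on $\mathbb R^n\times2B_2$, of total mass $\lesssim\|g\|_2^2$, such that for $|t|\le6R$,
$$m(t,x)\lesssim\rho^{-n}\int\omega\big(x+t\nabla\Phi_2(\eta)-x_0\big)\,d\mu(x_0,\eta).$$

*Proof.* Tile $\mathbb R^n$ by cubes $\theta$ of side $1/\rho$. For each $\theta$ meeting $\operatorname{supp}a_2$, choose $\eta_\theta$ in the intersection, and put $v^\theta=E_2(1_\theta g)$. The functions $v^\theta_y$ have boundedly overlapping Fourier supports. Hence $\|v_y\|_2^2\lesssim\sum_\theta\|v_y^\theta\|_2^2$.

Fix $\varphi\in C_c^\infty(\mathbb R^n)$ equal to $1$ on $B(0,\sqrt n)$. Then $v^\theta(\tau)=k_\tau*v^\theta(0)$, where
$$k_\tau(x)=(2\pi)^{-n}\int e^{i(x\cdot\xi+\tau\Phi_2(\xi))}\varphi(\rho(\xi-\eta_\theta))\,d\xi .$$
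Rescale, expand $\Phi_2$ to first order at $\eta_\theta$, and absorb the remainder into the amplitude. Integrating by parts $d$ times gives
$$|k_\tau(x)|\lesssim\langle\tau/R\rangle^d\rho^{-n}\omega(x+\tau\nabla\Phi_2(\eta_\theta))\qquad(\tau\in\mathbb R).$$

Let $e_\theta=\rho^{-n}\omega*|v^\theta(0)|^2$. Take $y=(t,x)$ with $|t|\le6R$, and any $z=(\tau,x')$. Cauchy–Schwarz and (7) give
$$|v^\theta(z)|^2\lesssim\langle\tau/R\rangle^{2d}e_\theta(x'+\tau\nabla\Phi_2(\eta_\theta))\lesssim\Big\langle\frac{z-y}\rho\Big\rangle^{3d}e_\theta(x+t\nabla\Phi_2(\eta_\theta)).$$
Multiply by $\rho^{-d}|\chi((z-y)/\rho)|^2$, integrate in $z$, and sum in $\theta$. The lemma follows with $\mu=\sum_\theta|v^\theta(0,x_0)|^2dx_0\otimes\delta_{\eta_\theta}$. Its mass is $\lesssim\|g\|_2^2$ by Plancherel. ∎

**Lemma 6.** Let $I,J$ be intervals with $R\le|t-t'|\le4R$ for all $t\in I$, $t'\in J$. Then
$$\|A_V(I)A_W(J)^*\|\lesssim R^{-\sigma}\|V_I\|_2\|W_J\|_2 .$$

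*Proof.* By translation in time, assume $I,J\subset[-5R,5R]$. Let $\|g\|_2=\|g'\|_2=1$, and put $v=E_2g$, $v'=E_2g'$, $F=\overline{V_I}$, $F'=\overline{W_J}$. We must bound
$$Q=\langle A_V(I)^*g,A_W(J)^*g'\rangle=\int a_1(\xi)^2\,\widehat{Fv}(\Sigma_1(\xi))\,\overline{\widehat{F'v'}(\Sigma_1(\xi))}\,d\xi .$$
Objects built from $F',v'$ carry a prime.

*Step 1: localization in spacetime.* For multi-indices $|\gamma|\le d$, put
$$F_{y,\gamma}(z)=\Big(\frac{z-y}\rho\Big)^\gamma\psi\Big(\frac{z-y}\rho\Big)F(z).$$
Then $Fv=\rho^{-d}\int F_{y,0}v_y\,dy$. Write $y=(t,x)$ and $y'=(t',x')$. Since $\psi$ has compact support, only pairs in
$$\mathcal D=\{(y,y'):\ |t|,|t'|\le6R,\ \ R/2\le|t-t'|\le5R\}$$
contribute. Thus $Q=\rho^{-2d}\iint_{\mathcal D}Q(y,y')\,dy\,dy'$, where
$$Q(y,y')=\int e^{-i(y-y')\cdot\Sigma_1(\xi)}a_1(\xi)^2\,G_y(\xi)\overline{G'_{y'}(\xi)}\,d\xi,$$
$$G_y(\xi)=\int e^{-i(z-y)\cdot\Sigma_1(\xi)}F_{y,0}(z)v_y(z)\,dz .$$
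Differentiating under the integral sign gives, for $0\le k\le d$,
$$|\nabla^kG_y(\xi)|\lesssim\rho^kh_y(\xi),\qquad h_y(\xi):=\sum_{|\gamma|\le d}\big|\widehat{F_{y,\gamma}v_y}(\Sigma_1(\xi))\big| .$$

Regard $\phi=(y-y')\cdot\Sigma_1(\xi)$ as a function of the variable $\rho\xi$. Its derivatives of order at least two are $O(1)$, because $|t-t'|\lesssim\rho^2$. In this variable, the operator $\langle\nabla\phi\rangle^{-2}(1+i\nabla\phi\cdot\nabla)$ fixes $e^{-i\phi}$. Its coefficients and their derivatives are $O(\langle\nabla\phi\rangle^{-1})$. Integrating by parts $d$ times gives
$$|Q(y,y')|\lesssim\int_{2B_1}\Omega\,h_y(\xi)h'_{y'}(\xi)\,d\xi,\qquad \Omega:=\omega\big(x-x'+(t-t')\nabla\Phi_1(\xi)\big). \tag{8}$$

*Step 2: a crossed Cauchy–Schwarz inequality.* The function $\widehat{v_y}$ is supported in the closed $1/\rho$-neighbourhood $\mathcal N$ of $\Sigma_2(\operatorname{supp}a_2)$. Put
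$$P(y,\alpha)=\rho^{-d}\sum_{|\gamma|\le d}|\widehat{F_{y,\gamma}}(\alpha)|^2,\qquad b(y,\xi)=\int1_{\mathcal N}(\Sigma_1(\xi)-\alpha)P(y,\alpha)\,d\alpha .$$
By Plancherel, $\iint P\,d\alpha\,dy\lesssim\|F\|_2^2$. Write $\widehat{F_{y,\gamma}v_y}$ as a convolution and apply Cauchy–Schwarz. This gives
$$h_y(\xi)\lesssim\rho^d\,m(y)^{1/2}b(y,\xi)^{1/2}.$$
Insert this in (8). Now apply Cauchy–Schwarz again, pairing $b$ with $m'$ and $b'$ with $m$:
$$|Q|^2\lesssim\Big(\iint_{\mathcal D}\int_{2B_1}\Omega\,b(y,\xi)\,m'(y')\Big)\Big(\iint_{\mathcal D}\int_{2B_1}\Omega\,b'(y',\xi)\,m(y)\Big). \tag{9}$$
The first factor equals $\iint P(y,\alpha)Z(y,\alpha)\,d\alpha\,dy$, where
$$Z(y,\alpha)=\int_{\{y':(y,y')\in\mathcal D\}}\int_{2B_1}1_{\mathcal N}(\Sigma_1(\xi)-\alpha)\,\Omega\,m'(y')\,d\xi\,dy' .$$
We claim that $Z\lesssim\rho^{1-n}=R^{-\sigma}$ uniformly. Given this, the first factor in (9) is $\lesssim R^{-\sigma}\|F\|_2^2$. By symmetry the second is $\lesssim R^{-\sigma}\|F'\|_2^2$, and the lemma follows.

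*Step 3: proof of the claim.* Write $\alpha=(\alpha_0,\bar\alpha)\in\mathbb R\times\mathbb R^n$. If $\Sigma_1(\xi)-\alpha\in\mathcal N$ and $R_0$ is large, then
$$\xi-\bar\alpha\in3B_2,\qquad|\Phi_1(\xi)-\Phi_2(\xi-\bar\alpha)-\alpha_0|\le C/\rho .$$
Apply Lemma 5 to $m'$, integrate in $x'$ using (7), and substitute $t-t'=R\tau$. This gives
$$Z\lesssim\sup_{x_1\in\mathbb R^n,\ \eta\in2B_2}\ R\iint_{\mathcal U}\omega\big(x_1+R\Psi_1(\tau,\xi)\big)\,1_{\{|\Psi_2(\xi)-\alpha_0|\le C/\rho\}}\,d\tau\,d\xi,$$
where $\mathcal U=\{\tfrac12\le|\tau|\le5,\ \xi\in2B_1,\ \xi-\bar\alpha\in3B_2\}$ and
$$\Psi_1=\tau\big(\nabla\Phi_1(\xi)-\nabla\Phi_2(\eta)\big),\qquad\Psi_2=\Phi_1(\xi)-\Phi_2(\xi-\bar\alpha).$$

The map $\Psi=(\Psi_1,\Psi_2)$ takes values in $\mathbb R^{n+1}$. Its Jacobian determinant is $\tau^{n-1}\Delta_1(\xi,\eta,\xi-\bar\alpha)$, which has modulus $\gtrsim1$ on $\mathcal U$ by (4). Its $C^2$ norm is uniformly bounded on a neighbourhood of $\mathcal U$ of fixed width. By the inverse function theorem, $\mathcal U$ is covered by $O(1)$ balls on each of which $\Psi$ is injective. Changing variables on each ball,
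$$Z\lesssim R\cdot(\rho/R)^n\cdot\rho^{-1}=\rho^{1-n}.\qquad∎$$

*Proof of Proposition 4.* Partition $\mathbb R^2$ into Whitney squares $I\times J$, where $I,J$ are dyadic intervals of the same length $\ell\ge R_0$, of two kinds:

- $\ell=R_0$, and $I,J$ are equal or adjacent;
- $I,J$ are neither equal nor adjacent, but their parents are adjacent.

On every square $|t-t'|\le4\ell$, and each $I$ occurs with $O(1)$ intervals $J$, and conversely. For every square,
$$\|A_V(S\cap I)A_W(T\cap J)^*\|\lesssim\ell^{-\sigma}\|V_{S\cap I}\|_2\|W_{T\cap J}\|_2 .$$
This follows from (5) with $s=2$ for the first kind, and from Lemma 6 for the second. Only squares with $4\ell\ge R$ meet $S\times T$. Sum over the squares of each size by Cauchy–Schwarz, and then sum the geometric series in $\ell$. ∎

## 4. Summation over scales

**Lemma 7.** Let $\mathcal B(S)=\int_S\mathfrak b(t)\,dt$, where $\mathfrak b$ is a bounded, compactly supported, weakly measurable family of operators on $L^2(\mathbb R^n)$. Put
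$$M(\ell)=\sup_{\operatorname{diam}S\le\ell}\|\mathcal B(S)\| .$$
Let $a,L>0$, and let $j_0\le0$ be an integer. Suppose that for each $j\ge j_0$ there is $\beta_j\ge0$ such that
$$\Theta(\mathcal B(S),\mathcal B(T))\le\kappa^{-a}\beta_j^2$$
whenever $0<\kappa\le1$, the sets $S,T$ have diameter at most $2^jL$, and $\operatorname{dist}(S,T)\ge\kappa2^jL$. Then, with an absolute implicit constant,
$$\|\mathcal B(\mathbb R)\|\lesssim M(2^{j_0}L)+\sum_{j\ge j_0}(2+|j|)^a\beta_j .$$

*Proof.* Let $\ell=2^jL$ and $\kappa=\kappa_j=(2+|j|)^{-2}$. Put
$$G_\tau=\bigcup_{i\in\mathbb Z}[\tau+i\ell,\ \tau+(i+1-\kappa)\ell].$$
Each point lies in $G_\tau$ for a fraction $1-\kappa$ of the values $\tau\in[0,\ell]$. Hence
$$(1-\kappa)\mathcal B(S)=\frac1\ell\int_0^\ell\mathcal B(S\cap G_\tau)\,d\tau .$$
If $\operatorname{diam}S\le2\ell$, then $S\cap G_\tau$ consists of at most three pieces. They have diameter at most $\ell$ and mutual distance at least $\kappa\ell$. By (6), $\|\mathcal B(S\cap G_\tau)\|\le M(\ell)+2\kappa^{-a/2}\beta_j$. Therefore
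$$M(2^{j+1}L)\le(1-\kappa_j)^{-1}\big(M(2^jL)+2(2+|j|)^a\beta_j\big).$$
Iterate, using $\prod_{j\in\mathbb Z}(1-\kappa_j)^{-1}<\infty$ and the compact support of $\mathfrak b$. ∎

For a weight $V$, put
$$M_V(\ell)=\sup_{\operatorname{diam}S\le\ell}\|A_V(S)\|,\qquad\beta_V(\ell)=\ell^{-\sigma/2}\sup_{|I|=\ell}\|V_I\|_2,$$
where $I$ ranges over intervals. Proposition 4 and Lemma 7 give, for all $L>0$ and $j_0\le0$,
$$\|A_V\|\lesssim M_V(2^{j_0}L)+\sum_{j\ge j_0}(2+|j|)^\sigma\beta_V(2^jL). \tag{10}$$

## 5. Proof of Theorem 3

Put $\varepsilon=(s-2)/2>0$. Call a weight $V$ a *block of scale $L$* if
$$|V|\le1/L,\qquad\text{and}\qquad\beta_V(\ell)\le(L/\ell)^\varepsilon\ \text{ for all }\ell\ge L .$$
Any weight dominated in modulus by a block is a block of the same scale. By (5), a block satisfies $M_V(L)\lesssim1$. So (10) with $j_0=0$ gives
$$\|A_V\|\lesssim1\quad\text{for every block }V. \tag{11}$$

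**Lemma 8.** Let $V,W$ be blocks of scales $L_1,L_2\le\ell$. Suppose $\operatorname{diam}S\le2\ell$ and $\operatorname{dist}(S,T)\ge\kappa\ell$, where $0<\kappa\le1$. The set $T$ may be unbounded. Then
$$\Theta(A_V(S),A_W(T))\lesssim\kappa^{-\sigma}(L_1L_2/\ell^2)^\varepsilon .$$

*Proof.* Let $T_0$ be the part of $T$ within distance $\ell$ of $S$. For $j\ge1$, let $T_j$ be the part at distance in $(2^{j-1}\ell,2^j\ell]$. Then $\operatorname{dist}(S,T_j)\ge\kappa2^{j-1}\ell$, and $T_j$ lies in an interval of length $2^{j+2}\ell$. By Proposition 4, the contribution of $T_j$ is
$$\lesssim(\kappa2^j\ell)^{-\sigma}\cdot\ell^{\sigma/2}(L_1/\ell)^\varepsilon\cdot(2^j\ell)^{\sigma/2}(L_2/\ell)^\varepsilon .$$
Sum in $j$. ∎

**Lemma 9.** There is $c>0$ with the following property. If $V,W$ are blocks of scales $L$ and $L/\Lambda$, where $\Lambda\ge1$, then $\Theta(A_V,A_W)\lesssim\Lambda^{-c}$.

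*Proof.* By the symmetry noted in Section 2, it suffices to bound $\mathcal B(\mathbb R)$, where $\mathcal B(S)=A_V(S)A_W^*$. Put $\delta=\varepsilon/(2\sigma+3)$.

*Step 1: if $\operatorname{diam}S\le L$, then $\|\mathcal B(S)\|\lesssim\Lambda^{-\delta}$.* Let $N=\lceil\Lambda^{2\delta}\rceil$. Up to a null set, cover $S$ by $N$ consecutive disjoint intervals $I_i$ of length $L/N$. Put $X_i=A_V(S\cap I_i)$ and $Y_i=A_W(3I_i)$. Then
$$\mathcal B(S)=\sum_iX_iY_i^*+\sum_iX_i\,A_W(\mathbb R\setminus3I_i)^* .$$
By Lemma 8 with $\ell=L$ and $\kappa=1/N$, the second sum has norm $\lesssim N^{1+\sigma}\Lambda^{-\varepsilon}\lesssim\Lambda^{-\delta}$.

For the first sum, (5) gives $\|X_i\|\lesssim1/N$. For any choice of signs, $\sum_i\pm Y_i$ is the operator of a weight dominated by $3|W|$, so it has norm $O(1)$ by (11). Averaging over signs gives $\sum_i\|Y_i^*g\|^2\lesssim\|g\|^2$. Hence
$$\Big\|\sum_iX_iY_i^*g\Big\|\le\Big(\sum_i\|X_i\|^2\Big)^{1/2}\Big(\sum_i\|Y_i^*g\|^2\Big)^{1/2}\lesssim N^{-1/2}\|g\|\le\Lambda^{-\delta}\|g\| .$$

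*Step 2: almost orthogonality.* Let $\ell\ge L$. Let $S,T$ have diameter at most $\ell$ and distance at least $\kappa\ell$, where $0<\kappa\le1$. We claim that
$$\Theta(\mathcal B(S),\mathcal B(T))\lesssim\kappa^{-\sigma}(L/\ell)^{2\varepsilon}. \tag{12}$$
Let $S',T'$ be the $\kappa\ell/3$-neighbourhoods of $S,T$. We have
$$\mathcal B(S)^*\mathcal B(T)=A_W\,[A_V(S)^*A_V(T)]\,A_W^*$$
and
$$\begin{aligned}\mathcal B(S)\mathcal B(T)^*={}&[A_V(S)A_W(\mathbb R\setminus S')^*]\,A_WA_V(T)^*\\&+A_V(S)A_W(S')^*\,[A_W(\mathbb R\setminus T')A_V(T)^*]\\&+A_V(S)\,[A_W(S')^*A_W(T')]\,A_V(T)^* .\end{aligned}$$
Each bracket has norm $\lesssim\kappa^{-\sigma}(L/\ell)^{2\varepsilon}$ by Lemma 8. Every other factor has norm $O(1)$ by (11). This proves (12).

*Step 3: conclusion.* Put $L_*=\Lambda^{\delta/2}L$. Step 1 and the triangle inequality give $\|\mathcal B(S)\|\lesssim\Lambda^{-\delta/2}$ whenever $\operatorname{diam}S\le L_*$. Apply Lemma 7 with base scale $L_*$, $j_0=0$ and $a=\sigma$. By (12) we may take $\beta_j=C2^{-j\varepsilon}\Lambda^{-\delta\varepsilon/2}$. Therefore
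$$\|A_VA_W^*\|\lesssim\Lambda^{-\delta/2}+\Lambda^{-\delta\varepsilon/2}.\qquad∎$$

*Proof of Theorem 3.* For $k\in\mathbb Z$, let $V^{(k)}=V\,1_{\{2^{-k-1}<|V|\le2^{-k}\}}$. By monotone convergence, we may assume that $V$ has compact support and that only finitely many $V^{(k)}$ are nonzero. Condition (3) is unaffected by unimodular factors, so it suffices to show $\|A_V\|\lesssim1$.

Let $L=2^k$. Since $\frac{n+3}2=\sigma+2$, condition (3) gives
$$\|V^{(k)}_I\|_2^2\le L^{-2}(2L)^s|I|^{\sigma+2-s}=2^s|I|^\sigma(L/|I|)^{2\varepsilon}.$$
So $2^{-s/2}V^{(k)}$ is a block of scale $2^k$. By Lemma 9, $\Theta(A_{V^{(k)}},A_{V^{(l)}})\lesssim2^{-c|k-l|}$. Now apply (6). ∎

## 6. Proofs of Theorem 1 and Theorem 2(a), (c)

Write $H=E_1f\,E_2g$.

### Theorem 1

Take $s=p'=\frac{n+3}2$, which exceeds $2$. Condition (3) then says exactly that $\|V\|_{L^{p',\infty}}\le1$. Theorem 1 follows from Theorem 3 and the standard duality
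$$\|H\|_{L^{p,1}}\approx\sup\Big\{\int|H||V|:\ \|V\|_{L^{p',\infty}}\le1\Big\}.\qquad∎$$

### Theorem 2(a)

The spatial Fourier support of $H(t)$ lies in a fixed compact set. By Bernstein's inequality we may decrease $r$ until equality holds in (2). This does not produce the excluded triple. There are three cases.

**Case $q\ge p$.** Hölder's inequality gives $\|H\|_{L^qL^r}\le\|H\|_{L^p}^{p/q}\|H\|_{L^\infty L^1}^{1-p/q}$. Use Theorem 1 and Plancherel.

**Case $1\le q<p$ and $r<2$.** Put $s=r'$, so that $2<s<p'<q'$. If $\|V\|_{L^{q'}_tL^s_x}\le1$, Hölder's inequality gives
$$\int_I\|V(t)\|_s^s\,dt\le|I|^{1-s/q'}=|I|^{\frac{n+3}2-s},$$
because $s/q=\frac{n+1}2$. So (3) holds, and Theorem 3 and duality give (1). This case includes the critical index for $n\ge4$.

**Case $r=2$.** Here $q=4/(n+1)\ge1$ and $n\neq3$. So $n=2$, $q=4/3$ and $\sigma=1/2$.

We first show that, for any weight $V$ and any set $S$ of finite measure,
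$$\|V(t)\|_2\le\lambda1_S(t)\ \text{ for all }t\quad\Longrightarrow\quad\|A_V\|\lesssim\lambda|S|^{1/4}. \tag{13}$$
Indeed, with $L=|S|>0$,
$$\beta_V(2^jL)\le\lambda(2^jL)^{-1/4}\min(2^jL,L)^{1/2}=\lambda L^{1/4}2^{-|j|/4}.$$
Apply (10) and let $j_0\to-\infty$. The term $M_V(2^{j_0}L)$ tends to zero by (5). This proves (13).

By duality, it remains to prove $\|A_V\|\lesssim1$ for weights with $\|V\|_{L^4_tL^2_x}\le1$. Put
$$S_k=\{t:\ 2^{-(k+1)/4}<\|V(t)\|_2\le2^{-k/4}\}.$$
Then $|S_k|\le2^{k+1}$ and $\|V_{S_k}\|_2\lesssim2^{k/4}$. By (13), $\|A_V(S)\|\lesssim1$ for every $S\subset S_k$. By (5), we may assume that only finitely many $S_k$ are nonempty. By (6), it then suffices to prove
$$\Theta(A_V(S_k),A_V(S_l))\lesssim\Lambda^{-1/32},\qquad\Lambda=2^{k-l}\ge1. \tag{14}$$

Tile $\mathbb R$ by intervals of length $D=2^k\Lambda^{-1/4}$. Call a tile $I$ *heavy* if $|S_l\cap I|>2^l\Lambda^{-1/8}$. There are at most $2\Lambda^{1/8}$ heavy tiles. Let $G$ be their union, and let $G'$ be the $D$-neighbourhood of $G$. We need three bounds.

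1. Since $|G'|\le6\cdot2^k\Lambda^{-1/8}$, (13) gives $\|A_V(S_k\cap G')\|\lesssim\Lambda^{-1/32}$.

2. Let $W=V_{S_l\setminus G}$. Applying (13) on each tile that is not heavy gives $M_W(D)\lesssim\Lambda^{-1/32}$. Also
$$\beta_W(2^jD)\lesssim(2^jD)^{-1/4}2^{l/4}=2^{-j/4}\Lambda^{-3/16}.$$
So (10), with base scale $D$ and $j_0=0$, gives $\|A_V(S_l\setminus G)\|\lesssim\Lambda^{-1/32}$.

3. By Proposition 4,
$$\Theta\big(A_V(S_k\setminus G'),A_V(S_l\cap G)\big)\lesssim D^{-1/2}2^{(k+l)/4}=\Lambda^{-1/8}.$$

These bounds and the subadditivity of $\Theta$ give (14). ∎

### Theorem 2(c)

We may choose the balls in Section 2 so that $D^2\Phi_j$ is invertible on $4B_j$. By stationary phase, the convolution kernel of $E_jE_j^*$ is $O(\langle t\rangle^{-3/2})$. This is integrable in $t$. So Young's inequality and $TT^*$ give $\|E_jg\|_{L^2_tL^\infty_x}\lesssim\|g\|_2$.

If $\operatorname{dist}(S,T)\ge R$ and $g,g'$ are unit vectors, it follows that
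$$|\langle A_V(S)^*g,A_W(T)^*g'\rangle|\lesssim R^{-3/2}\|V_SE_2g\|_1\|W_TE_2g'\|_1\lesssim R^{-3/2}\|V_S\|_{L^2L^1}\|W_T\|_{L^2L^1}.$$
Fix $S,T,g,g'$. Apply bilinear complex interpolation between this bound and Proposition 4, in which now $\sigma=1$. For $s=r'\in[1,2)$ we obtain
$$\Theta(A_V(S),A_W(T))\lesssim R^{-a}\|V_S\|_{L^2L^s}\|W_T\|_{L^2L^s},\qquad a=\tfrac12+\tfrac1s>1 .$$

Let $V$ be a weight with $\|V\|_{L^\infty_tL^s_x}\le1$. Lemma 7 applies to $\mathcal B(S)=A_V(S)$ with $L=1$, $j_0=0$ and $\beta_j=C2^{j(1-a)/2}$. Also $M_V(1)\lesssim1$ by (5). Hence $\|A_V\|\lesssim1$, and duality gives (1). ∎

## 7. Failure in three dimensions: Theorem 2(b)

We return to the original operators $E_j$, and we do not assume (H). We may shrink $K_1,K_2$ to closed balls. Suppose that (1) holds for $(n,q,r)=(3,1,2)$, and let $C_*<\infty$ be the best constant. We will exceed $C_*$ by placing many copies of a near-extremizer along one long wave packet.

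**A maximal inequality with the same constant.** For finite families $(f_i)$ and $(g_k)$,
$$\int\max_{i,k}\|E_1f_i(t)\,E_2g_k(t)\|_{L^2_x}\,dt\le C_*\Big(\sum_i\|f_i\|_2^2\Big)^{1/2}\Big(\sum_k\|g_k\|_2^2\Big)^{1/2}. \tag{15}$$
To see this, let $f=\sum\epsilon_if_i$ and $g=\sum\epsilon_k'g_k$, with independent random signs. Then $E_1f_i\,E_2g_k=\mathbb E[\epsilon_i\epsilon'_k\,E_1f\,E_2g]$. So the integrand in (15) is at most $\mathbb E\|E_1f(t)E_2g(t)\|_2$. Its integral is at most $C_*\mathbb E(\|f\|_2\|g\|_2)$, and Cauchy–Schwarz gives (15).

**The near-extremizer.** Fix $\delta>0$. Choose unit vectors $f,g$, with $g\in C_c^\infty(\operatorname{int}K_2)$, such that $u=E_1f$ and $v=E_2g$ satisfy $\|uv\|_{L^1L^2}>C_*-\delta$. Let $\Gamma=1+\max_j\sup_{K_j}|\nabla\Phi_j|$. By Plancherel,
$$\|v(t)\|_2=(2\pi)^{3/2},\qquad\||x|v(t)\|_2\le(2\pi)^{3/2}(\|\nabla g\|_2+\Gamma|t|).$$
Hence, for every sufficiently large integer $N$,
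$$\int_{|t|<N/4}\|u(t)v(t)\|_2\,dt>C_*-\delta,\qquad\|v(t)\|_{L^2(|x|\le4\Gamma N)}\ge1\quad(|t|\le N). \tag{16}$$

**The long packet.** Let $\xi_0$ be the centre of $K_1$, and put $\nu=\nabla\Phi_1(\xi_0)$. Let $f_0$ be the $L^2$-normalized indicator of $B(\xi_0,c_0/N)$, and put $U=E_1f_0$. If $c_0$ is small, Taylor expansion of the phase gives
$$|U(t,x)|\ge cN^{-3/2}\qquad\text{for }|t|\le2N^2,\ \ |x+t\nu|\le5\Gamma N. \tag{17}$$
The constants $c_0,c>0$ do not depend on $N$, $\delta$, $f$ or $g$.

**The contradiction.** For $1\le k\le N$, put
$$z_k=kN(1,-\nu),\qquad u_k=N^{-1/2}u(\cdot-z_k),\qquad v_k=N^{-1/2}v(\cdot-z_k).$$
Let $a,b\ge0$ with $a^2+b^2=1$. Apply (15) to the families of waves $\{au_1,\dots,au_N,bU\}$ and $\{v_1,\dots,v_N\}$. The right side is $C_*$. We bound the left side below on two disjoint sets of times.

- When $|t-kN|<N/4$, use the product $au_kv_k$. By (16), these times contribute at least $a(C_*-\delta)$ in total.
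- When $N/4<t-kN<3N/4$, use the product $bUv_k$. By (16) and (17), its $L^2_x$ norm is at least $bcN^{-2}$. These times have total measure $N^2/2$, so they contribute at least $bc/2$.

Thus $a(C_*-\delta)+bc/2\le C_*$. Let $\delta\to0$ and maximize over $a,b$. This gives $(C_*^2+c^2/4)^{1/2}\le C_*$, a contradiction. ∎

## 8. Optimality

Assume (H), and take interior points $\xi_j\in K_j$. We recall the standard example. Let $w$ be as in (H), let $e=w/|w|$, and let $\pi$ be the orthogonal projection onto $w^\perp$. For $R\ge1$ and a small $c_0$, let $f_j$ be the $L^2$-normalized indicator of
$$\{\xi:\ |(\xi-\xi_j)\cdot e|\le c_0R^{-1},\ \ |\pi(\xi-\xi_j)|\le c_0R^{-1/2}\}.$$
Since $\pi\nabla\Phi_1(\xi_1)=\pi\nabla\Phi_2(\xi_2)$, Taylor expansion gives $|E_1f_1\,E_2f_2|\gtrsim R^{-(n+1)/2}$ on
$$\mathcal P_R=\{|t|\le R,\ \ |x\cdot e|\le R,\ \ |\pi(x+t\nabla\Phi_1(\xi_1))|\le R^{1/2}\}.$$
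Letting $R\to\infty$ shows that (2) is necessary. Together with Theorem 2 and Bernstein's inequality, this proves the Corollary.

Now let $X$ be any rearrangement-invariant Banach function space on $\mathbb R^{1+n}$ for which $\|E_1f\,E_2g\|_X\lesssim\|f\|_2\|g\|_2$. Since $|\mathcal P_R|\approx R^{(n+3)/2}$, the example gives
$$\|1_G\|_X\lesssim1+|G|^{1/p}$$
for every set $G$ of finite measure. The layer-cake formula then gives, for every function $H$,
$$\|H\|_X\le\int_0^{\|H\|_\infty}\|1_{\{|H|>\lambda\}}\|_X\,d\lambda\lesssim\|H\|_\infty+\|H\|_{L^{p,1}} .$$
So every such estimate follows from Theorem 1 and the trivial $L^\infty$ bound. In other words, $L^{p,1}\cap L^\infty$ is the smallest rearrangement-invariant Banach function space into which the bilinear extension operator maps $L^2\times L^2$ boundedly.
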